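\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\title[Conformal dimension of Julia sets]{Conformal dimension of Julia sets that split along thin multicurves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Confdim}{Confdim}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}

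\begin{abstract}
Suppose that a post-critically finite rational map decomposes along an invariant multicurve, and that the decomposition can be realised by cutting the Julia set at countably many points. We prove that the (Ahlfors regular) conformal dimension of the Julia set is the maximum of the conformal dimensions of the small Julia sets and the critical exponent of the multicurve. This reduces the computation of conformal dimension, for all post-critically finite maps, to the case of Sierpi\'nski carpets. It also gives a connected Julia set of conformal dimension exactly $3/2$, and shows that the conformal dimension is $1$ precisely for crochet maps, which was previously known in the hyperbolic case.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Overview}
The (Ahlfors regular) conformal dimension $\Confdim X$ of a metric space $X$ is the infimum of those $Q$ for which $X$ is quasisymmetric to an Ahlfors $Q$-regular space. For the Julia set $J_f$ of a post-critically finite rational map $f$, it is an invariant of topological conjugacy \cite{HP09}. It has been expressed as a critical exponent for combinatorial modulus \cite{Car13} and, for hyperbolic maps, for energies of graph maps \cite{PT21}; see \cite{Nek26} for recent work in terms of self-similar groups. Few values are known. It is $1$ for post-critically finite polynomials \cite{Car14,Kin17} and $2$ when $J_f$ is the sphere. Non-integer values have been computed for certain disconnected Julia sets, namely Cantor sets of circles \cite{HP12}.

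Carrasco and Mackay \cite{CM} proved that if a hyperbolic group which is not virtually free splits over elementary subgroups, then the conformal dimension of its boundary is the maximum of $1$ and the values for the vertex groups. Rational maps split too, along invariant multicurves \cite{Pil03}. Dudko, Hlushchanka and Schleicher \cite{DHS} showed that a post-critically finite map with non-empty Fatou set decomposes into maps whose Julia sets are Sierpi\'nski carpets and \emph{crochet maps}, whose Fatou components are linked by countable chains. For hyperbolic $f$, Park \cite{Par22} showed that the pieces of a decomposition give lower bounds for $\Confdim J_f$, and that $\Confdim J_f=1$ exactly when $f$ is a crochet map. This left two problems open: whether the pieces determine the conformal dimension, as they do for groups, and whether the classification in dimension one holds when there are critical points in the Julia set. We solve both.

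Throughout, $f$ is a post-critically finite rational map of degree at least $2$ with non-empty Fatou set, and $J=J_f$. We fix a finite set $P$ containing the critical values, with $f(P)\subset P$ and $|P|\geq3$, and put $S=\Ch\setminus P$.

A simple closed curve in $S$ is \emph{trivial} if it bounds a disc missing $P$, \emph{peripheral} if it bounds a disc containing exactly one point of $P$, and \emph{essential} otherwise. A \emph{multicurve} $\Gamma$ is a set of disjoint, pairwise non-isotopic, essential curves. It is \emph{invariant} if the essential components of $f^{-1}(\bigcup\Gamma)$ represent exactly the isotopy classes in $\Gamma$. For $p\geq1$ define a matrix indexed by $\Gamma$ by
\[
T_p(\gamma,\gamma')=\sum_c \deg(f|_c)^{1-p},
\]
where $c$ runs over the components of $f^{-1}(\gamma')$ isotopic to $\gamma$. Following \cite{HP08}, and writing $r(\cdot)$ for spectral radius, let
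\[
Q(\Gamma)=\inf\{p>1: r(T_p)<1\}.
\]
Cutting along an invariant multicurve and capping the holes with discs gives finitely many spheres. The return maps to the periodic spheres are equivalent to post-critically finite rational maps, the \emph{small maps} of $\Gamma$; see Section~\ref{sec:split}.

The following condition plays the role of elementary edge groups.

\begin{definition}\label{def:thin}
A multicurve $\Gamma$ is \emph{thin} if there is a finite graph $E\subset\Ch$, with $E\cap J$ countable, so that each component of $\Ch\setminus(E\cup P)$ can be homotoped in $S$ to miss $\bigcup\Gamma$.
\end{definition}

The graph need not be connected or invariant. For instance, $\Gamma$ is thin if its curves meet $J$ in a countable set.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a non-empty invariant multicurve for $f$, with small maps $\{g_i\}$. If $\Gamma$ is thin, then
\[
\Confdim J_f=\max\Big(\{Q(\Gamma)\}\cup\{\Confdim J_{g_i}\}\Big).
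\]
The inequality $\geq$ holds whether or not $\Gamma$ is thin.
\end{theorem}

A \emph{transversal} of $J$ is a subset which meets every non-degenerate continuum in $J$. The next two results describe the maps to which Theorem~\ref{thm:main} cannot be applied.

\begin{theorem}\label{thm:transversal}
If $J$ has a countable transversal, then $\Confdim J=1$.
\end{theorem}

\begin{theorem}\label{thm:trichotomy}
Either $J$ is a Sierpi\'nski carpet, or $J$ has a countable transversal, or $f$ has a non-empty thin invariant multicurve.
\end{theorem}

Small maps satisfy our standing assumptions and have fewer marked points than $f$ (Lemma~\ref{lem:small}). So induction on $|P|$ gives the following.

\begin{corollary}\label{cor:hierarchy}
Every post-critically finite rational map $f$ with non-empty Fatou set has a finite hierarchy of decompositions along thin invariant multicurves, ending in maps whose Julia sets are carpets or have countable transversals. For any such hierarchy, $\Confdim J_f$ is the maximum of $1$, the exponents $Q(\Gamma)$ of the multicurves used, and the conformal dimensions of the terminal carpets.
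\end{corollary}

In particular, if no carpet appears then the conformal dimension can be read off from finitely many explicit matrices.

We now turn to dimension one. By \cite{DHS}, each of the following conditions is equivalent to $f$ being a crochet map.
\begin{itemize}
\item[(a)] Some finite connected forward invariant graph contains the post-critical set and meets $J$ in a countable set.
\item[(b)] The smallest closed equivalence relation on $\Ch$ which collapses every Fatou component has only one class.
\end{itemize}

\begin{corollary}\label{cor:one}
For a post-critically finite rational map $f$ with non-empty Fatou set, the following are equivalent:
\begin{enumerate}
\item $\Confdim J=1$;
\item $J$ has a countable transversal;
\item every family of disjoint non-degenerate continua in $J$ is countable;
\item $f$ is a crochet map.
\end{enumerate}
\end{corollary}

Thus for these Julia sets, having conformal dimension one is a topological property.

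\begin{proof}
Theorem~\ref{thm:transversal} is (2)$\Rightarrow$(1). We prove (1)$\Rightarrow$(2) by induction on $|P|$. If $J$ were a carpet, its peripheral circles would be uniformly relatively separated uniform quasicircles \cite{BLM16}. Such a carpet is annularly linearly connected, so it has conformal dimension greater than $1$ by \cite{Mac10}. By Theorem~\ref{thm:trichotomy} we may therefore assume that there is a non-empty thin invariant multicurve $\Gamma$. By Theorem~\ref{thm:main} and induction, $Q(\Gamma)=1$ and the Julia set of each small map has a countable transversal. Proposition~\ref{prop:up} now gives (2).

Clearly (2) implies (3). If (b) fails, there is a non-constant continuous function $\Ch\to\mathbb R$ which is constant on each Fatou component. Uncountably many of its level sets lie in $J$ and separate the sphere, and each of these contains a non-degenerate continuum. So (3) implies (4).

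Finally, assume (a). If the post-critical set has only two points then $J$ is a circle. Otherwise take $P$ to be the post-critical set. The complementary components of the graph are discs missing $P$, so Lemma~\ref{lem:discs} gives (2).
\end{proof}

\subsection{An example}
Let $a\in(0,1)$ solve $a^4+1=2a$, so $a\approx0.544$, and let
\[
f(z)=\frac a4\left(z^4+2+z^{-4}\right).
\]
The critical values are $0$, $a$ and $\infty$, with orbits $0\mapsto\infty\mapsto\infty$ and $a\mapsto1/a\mapsto1/a$. Take $P=\{0,a,1/a,\infty\}$ and $E=[0,a]\cup[1/a,\infty]$, and let $\gamma$ be a core curve of the annulus $\Ch\setminus E$.

The preimage of $[0,a]$ is the unit circle. The preimage of $[1/a,\infty]$ consists of the star $\{z^4\in[0,a^4]\}$ and its reflection in the unit circle. So $f^{-1}(\gamma)$ has two components, each isotopic to $\gamma$ and of degree $4$. Hence $\Gamma=\{\gamma\}$ is invariant, $T_p=(2\cdot4^{1-p})$, and $Q(\Gamma)=3/2$.

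For $x\geq1/a$ we have $xf'(x)/f(x)=4(x^4-1)/(x^4+1)>3$. Therefore all points of $E$ other than $a$ and $1/a$ are attracted to $\infty$, and $\Gamma$ is thin. The only periodic small sphere is the one containing $\infty$. Its return map has degree $4$ and two fixed critical points of local degree $4$, so the small map is $z^4$. By Theorem~\ref{thm:main},
\[
\Confdim J_f=\tfrac32.
\]
We know of no earlier computation of a non-integer conformal dimension for a connected Julia set.

\subsection{Idea of proof}
Fix $p>1$, and let $a_n$ be the combinatorial $p$-modulus, at the $n$th scale, of the continua in $J$ of some definite diameter. To bound $\Confdim J$ by $p$ we must show that $a_n\to0$.

The key idea comes from Carrasco and Mackay \cite[\S1.3]{CM}. Surround a point by $N$ annuli of geometrically decreasing size, and deform them so that each has width $1/N$. Inside each annulus, use a rescaled copy of a weight from an earlier stage. The continua through the point then have modulus at most
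\[
CN^{1-p}\max_{j<n}a_j .
\]
This requires no knowledge of how to cut the annuli, since the unknown cost of doing so is fed back into a recursion.

In \cite{CM} these deformations are organised along a Bass--Serre tree. Here the small Julia sets may be pinched, and there may be uncountably many curves between them, so we organise them differently. We enumerate the cut points and use $N_k$ annuli at the $k$th one, with $\sum_kN_k^{1-p}$ small. Each deformation deals with an open subset of the space of continua, and by compactness only finitely many are needed. If the cut points form a transversal, we obtain $a_n\leq\frac12\max\{a_{n-1},\ldots,a_{n-N}\}$ for some $N$, and we are done.

In general some continua avoid all the cut points. We show that each has a forward image which comes either from a small Julia set or from a Cantor set of circles modelled on $\Gamma$. These families have small modulus when $p$ exceeds the claimed bound, and they fit into the same recursion.

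\subsection{Outline of paper}
Section~\ref{sec:prelim} recalls the expanding metric and combinatorial modulus. Section~\ref{sec:countable} carries out the recursion and proves Theorem~\ref{thm:transversal}. In Section~\ref{sec:subsystems} we build model spaces and lift continua to them. We prove Theorem~\ref{thm:main} in Section~\ref{sec:split} and Theorem~\ref{thm:trichotomy} in Section~\ref{sec:existence}.

\subsection{Notation}
The letter $C$ denotes a constant which may change from line to line. It may depend on the maps, on $p$ and on fixed choices, but never on a level $m$ or $n$. We write $A\asymp B$ if $A/C\leq B\leq CA$. Finite sets count as countable.

\section{Expansion and combinatorial modulus}\label{sec:prelim}

This section collects standard facts in the form we need. Recall that $J$ is connected and locally connected \cite[\S19]{Mil06}.

\subsection{The metrics $d_n$}
Give each point of $P\setminus J$ the weight $\infty$. Give each $y\in P\cap J$ four times the least common multiple of the local degrees $\deg_xf^n$ with $f^n(x)=y$; this is finite, as no critical point in $J$ is periodic. The resulting orbifold is hyperbolic, and $f$ strictly expands its hyperbolic metric $\sigma$ \cite[\S19]{Mil06}.

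Remove from $\Ch$ small smooth open discs about the points of $P\setminus J$, chosen in the Fatou set and with forward invariant union. Call the remainder $L$. The sets $L_n=f^{-n}(L)$ are compact and connected, and they decrease to $J$. Let $d_n$ be the path metric on $L_n$ given by $(f^n)^*\sigma$. We write $B_n(x,r)$ and $\diam_n$ for open balls and diameters in this metric.

\begin{lemma}\label{lem:metric}
The following hold for all $n$, with constants independent of $n$.
\begin{enumerate}
\item There is $\lambda>1$ with $d_{n+1}\geq\lambda d_n$ on $L_{n+1}$.
\item For each $\epsilon>0$ there is $\delta>0$ so that if $Z\subset J$ is connected and $\diam_0f^n(Z)<\delta$, then $\diam_nZ<\epsilon$.
\item A $d_n$-ball of radius $R$ contains at most $C(R)$ points of any fibre of $f^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Expansion is uniform on the compact set $L_1$, which gives (1). A small subset of $J$ lies in a small ball which either misses $P$ or meets it only at its centre. Lifting radii shows that each component of the preimage of this ball lies in a $d_n$-ball of the same radius, which gives (2). For (3), pull back the orbifold structure so that $f^n:L_n\to L$ is an orbifold covering. The universal orbifold cover of $L$ then maps onto $L_n$, taking balls onto balls, and its deck group over $L$ acts properly and cocompactly.
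\end{proof}

Since $S$ deformation retracts to $L\setminus P$, we may keep our curves, surfaces and homotopies in $L\setminus P$. For a path $\alpha$ in $L\setminus P$, let $|\alpha|$ be the infimal $\sigma$-length of a path homotopic to it in $L\setminus P$ relative to its endpoints.

\begin{lemma}\label{lem:paths}
The endpoints of any $f^n$-lift of $\alpha$ are at $d_n$-distance at most $|\alpha|$. Moreover, $|\alpha|$ is bounded on any $d_0$-equicontinuous family of paths $[0,1]\to L\setminus P$.
\end{lemma}

\begin{proof}
The first claim follows by lifting homotopies. For the second, cut each path into boundedly many subpaths, each in a small disc containing at most one point of $P$. Each subpath is homotopic to a short one, because any winding about a cone point can be done on an arbitrarily small circle.
\end{proof}

\subsection{Modulus}
Fix a finite cover $\cU_0$ of $J$ by small connected relatively open sets. Let $\cU_n$ be the family of components of the sets $f^{-n}(U)$, $U\in\cU_0$. We call these the \emph{tiles of level $n$}. For $m\leq n$, the map $f^m$ sends each tile of level $n$ onto a tile of level $n-m$. By Lemma~\ref{lem:metric}(2) we may assume that $\diam_nU\leq1/10$ for all $U\in\cU_n$. By Lemma~\ref{lem:metric}(3),
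\begin{equation}\label{eq:count}
\#\{U\in\cU_n: U\cap B_m(x,R)\neq\emptyset,\ f^m(U)=U'\}\leq C(R+1)
\end{equation}
for every $U'\in\cU_{n-m}$. In particular, a $d_n$-ball of bounded radius meets boundedly many tiles of level $n$.

A \emph{weight} on a finite cover $\cU$ is a function $\rho:\cU\to[0,\infty)$. Put
\[
\ell_\rho(K)=\sum_{U\cap K\neq\emptyset}\rho(U),\qquad \Vol_p(\rho)=\sum_{U}\rho(U)^p.
\]
The weight is \emph{admissible} for a family of sets $\cK$ if $\ell_\rho(K)\geq1$ for all $K\in\cK$. The \emph{modulus} $\Mod_p(\cK,\cU)$ is the least volume of an admissible weight. Taking maxima of weights shows that it is subadditive in $\cK$.

We call a family $\cK$ of subsets of $J$ \emph{$p$-null} if $\Mod_p(\cK,\cU_n)\to0$. Let $\cC_\delta$ be the family of continua $K\subset J$ with $\diam_0K\geq\delta$.

\begin{theorem}[{Keith--Kleiner, Carrasco \cite[\S3]{Car13}}]\label{thm:kkc}
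If $p>\Confdim J$, then $\cC_\delta$ is $p$-null for every $\delta>0$. Conversely, there is $\delta_0>0$ so that if $\cC_\delta$ is $p$-null for some $\delta\leq\delta_0$, then $\Confdim J\leq p$.
\end{theorem}

Here one uses a visual metric on $J$, which is quasisymmetric to the spherical metric and makes the tiles of level $n$ uniformly comparable to balls of radius $e^{-\epsilon n}$ \cite{HP09}. The theorem is usually stated for paths. Using continua changes the modulus by a bounded factor: the tiles meeting a continuum have path connected union, and each tile meets boundedly many others.

\section{Countably many cuts}\label{sec:countable}

Our goal in this section is the following criterion, which is the source of all our upper bounds.

\begin{theorem}\label{thm:countable}
Let $p>1$, let $D\subset J$ be countable, and let $\cK_1,\cK_2,\ldots$ be $p$-null families. Suppose that for every non-degenerate continuum $K\subset J$, some $f^j(K)$, $j\geq0$, meets $D$ or belongs to some $\cK_i$. Then $\Confdim J\leq p$.
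\end{theorem}

Since $J$ is a continuum we have $\Confdim J\geq1$, so Theorem~\ref{thm:transversal} follows on taking the families $\cK_i$ to be empty.

Fix $\delta\leq\min\{1,\delta_0\}$ which works in Lemma~\ref{lem:metric}(2) for $\epsilon=1$. Put $\cC=\cC_\delta$ and $a_n=\Mod_p(\cC,\cU_n)$. The space $\cC$ is compact in the Hausdorff topology. Fix $m_0$ with $\lambda^{m_0}\geq10/\delta$, and define the shells
\[
R_m(x)=\{y\in J:1\leq d_m(x,y)\leq2\}.
\]

\begin{lemma}\label{lem:shell}
For $x\in J$ and $m_0\leq m\leq n$ there is a weight $\rho_{x,m}$ on $\cU_n$, supported on the tiles meeting $R_m(x)$, with $\Vol_p(\rho_{x,m})\leq Ca_{n-m}$, which is admissible for the members of $\cC$ that meet $B_m(x,1)$.
\end{lemma}

\begin{proof}
Let $\rho$ be an optimal weight for $\cC$ on $\cU_{n-m}$. Set $\rho_{x,m}(U)=\rho(f^mU)$ if $U$ meets $R_m(x)$, and $\rho_{x,m}(U)=0$ otherwise. The volume bound follows from \eqref{eq:count}.

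Suppose $K\in\cC$ meets $B_m(x,1)$. As $\diam_mK\geq10$, there is a subcontinuum $K'\subset K\cap R_m(x)$ on which $d_m(x,\cdot)$ takes both values $1$ and $2$. So $\diam_mK'\geq1$, and $f^m(K')\in\cC$ by the choice of $\delta$. Each tile of level $n-m$ meeting $f^m(K')$ is the image of a tile meeting $K'$. Hence $\ell_{\rho_{x,m}}(K)\geq\ell_\rho(f^mK')\geq1$.
\end{proof}

The next lemma is the deformation of \cite{CM}, applied at a single point.

\begin{lemma}\label{lem:point}
Let $x\in J$ and $N\geq1$. The set $\cO$ of those $K\in\cC$ which meet $B_{Nm_0}(x,1)$ is open in $\cC$, and for $n\geq Nm_0$,
\[
\Mod_p(\cO,\cU_n)\leq CN^{1-p}\max_{1\leq i\leq N}a_{n-im_0},
\]
where $C$ does not depend on $x$ or $N$.
\end{lemma}

\begin{proof}
Meeting an open set is an open condition. By Lemma~\ref{lem:shell}, the weight $\frac1N\sum_{i=1}^N\rho_{x,im_0}$ is admissible for $\cO$. If $i<j$, a tile of level $n$ meeting $R_{jm_0}(x)$ lies within $d_{im_0}$-distance $3/10$ of $x$, so it misses $R_{im_0}(x)$. Thus the summands have disjoint supports, and the volume is at most $CN^{-p}\sum_ia_{n-im_0}$.
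\end{proof}

We also need a form of the submultiplicativity of modulus from \cite{BK13}.

\begin{lemma}\label{lem:submult}
Let $\rho$ be a weight on $\cU_m$, where $m\geq m_0$. The set $\cO=\{K\in\cC:\ell_\rho(K)\geq1\}$ is open in $\cC$, and $\Mod_p(\cO,\cU_n)\leq C\Vol_p(\rho)\,a_{n-m}$ for $n\geq m$, where $C$ does not depend on $\rho$.
\end{lemma}

\begin{proof}
A continuum close to $K$ meets every tile of level $m$ that $K$ meets, so $\cO$ is open. Choose $x_U\in U$ for each $U\in\cU_m$. Since $U\subset B_m(x_U,1)$, the weight $\sum_U\rho(U)\rho_{x_U,m}$ is admissible for $\cO$. By \eqref{eq:count}, each tile of level $n$ lies in the support of boundedly many summands. So the volume is at most $C\sum_U\rho(U)^pa_{n-m}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:countable}]
Composing a weight with $f^j$ multiplies its volume by at most $(\deg f)^j$. So each family $\{K\in\cC:f^j(K)\in\cK_i\}$ is $p$-null. By hypothesis, $\cC$ is covered by these families together with the families $\{K\in\cC:x\in K\}$ for $x\in\bigcup_jf^{-j}(D)$. List all of them in one sequence, indexed by $k\geq1$.

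The $k$th family lies in an open set $\cO_k\subset\cC$ for which there is $n_k$ with
\[
\Mod_p(\cO_k,\cU_n)\leq2^{-k-1}\max_{1\leq j\leq n_k}a_{n-j}\qquad\text{for all }n\geq n_k.
\]
For the family of continua through a point, this is Lemma~\ref{lem:point} with $N$ large, using $p>1$. For a $p$-null family it is Lemma~\ref{lem:submult}, applied to an admissible weight of small volume.

Finitely many of the sets $\cO_k$ cover $\cC$. If $N$ is the largest of the corresponding numbers $n_k$, subadditivity gives
\[
a_n\leq\tfrac12\max\{a_{n-1},\ldots,a_{n-N}\}\qquad\text{for all }n\geq N.
\]
So $a_n\to0$, and Theorem~\ref{thm:kkc} completes the proof.
\end{proof}

\section{Subsystems and their limit spaces}\label{sec:subsystems}

In this section we associate a model space to a subset of $S$ which is invariant up to homotopy. The construction is that of Ishii--Smillie \cite{IS10} and Nekrashevych \cite{Nek14}. We then compare moduli in the model and in $J$, and lift continua from $J$ to the model.

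\subsection{The limit space}
A \emph{subsystem} consists of a set $A\subset L\setminus P$ homeomorphic to a finite simplicial complex, a union $A'$ of components of $f^{-1}(A)$, and a homotopy in $L\setminus P$ from the inclusion of $A'$ to a map $\iota:A'\to A$. It is \emph{full} if $A'=f^{-1}(A)$. Its \emph{limit space} is
\[
Y=\{(y_0,y_1,\ldots):y_i\in A',\ f(y_i)=\iota(y_{i+1})\text{ for all }i\}.
\]
Let $Y_n$ be the corresponding space of sequences $(y_0,\ldots,y_{n-1})$.

The map $Y_n\to A$ given by $f(y_{n-1})$ is a finite covering, possibly with empty fibres over some components. This follows by induction, since $Y_{n+1}\to A'$ is the pullback of $Y_n\to A$ by $\iota$. Fix a triangulation of $A$, lift its open simplices to $Y_n$, and take their preimages in $Y$. This gives a partition $\cV_n$ of $Y$ into \emph{cells of level $n$}. Note that $Y$ and its cells depend only on the triangulation and the two maps $f,\iota:A'\to A$.

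We define $\Phi_n:Y_n\to f^{-n}(A)$ so that $f^{n-1}\Phi_n(y)=y_{n-1}$. Let $\Phi_1$ be the inclusion. Given $y\in Y_{n+1}$, reverse the track of the homotopy at $y_n$ to get a path from $f(y_{n-1})$ to $y_n$. Lift it by $f^n$, starting at $\Phi_n(y_0,\ldots,y_{n-1})$, and let $\Phi_{n+1}(y)$ be the endpoint. Each step can be undone by lifting the track forwards. Hence $\Phi_n$ is an embedding, and it is onto $f^{-n}(A)$ if the subsystem is full.

Regard each $\Phi_n$ as a map on $Y$. By Lemma~\ref{lem:paths}, $d_n(\Phi_n,\Phi_{n+1})\leq C$. So by Lemma~\ref{lem:metric}(1) the maps $\Phi_n$ converge uniformly to a map $\Phi:Y\to J$ with
\begin{equation}\label{eq:shadow}
d_n(\Phi_n,\Phi)\leq C,\qquad f\circ\Phi=\Phi\circ s,
\end{equation}
where $s$ is the shift on $Y$.

\begin{lemma}\label{lem:transfer}
For any $Z\subset Y$, the number of cells of level $n$ meeting $Z$ is comparable to the number of tiles of level $n$ meeting $\Phi(Z)$. For any family $\cK$ of non-empty subsets of $Y$,
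\[
\Mod_p(\cK,\cV_n)\asymp\Mod_p(\Phi(\cK),\cU_n).
\]
\end{lemma}

\begin{proof}
The map $\Phi_n$ sends distinct cells into distinct $f^n$-lifts of simplices. These lifts have bounded $d_n$-diameter by Lemma~\ref{lem:paths}. So by \eqref{eq:shadow}, \eqref{eq:count} and Lemma~\ref{lem:metric}(3), the relation $U\cap\Phi(V)\neq\emptyset$ relates each cell $V$ to boundedly many tiles $U$, and each tile to boundedly many cells. This gives the first claim. For the second, transfer a weight in either direction by summing over related sets. This preserves admissibility and multiplies volume by a bounded factor.
\end{proof}

\subsection{Lifting continua}

\begin{proposition}\label{prop:lift}
Suppose the subsystem is full. Let $E$ be a finite graph, possibly empty, so that each component of $\Ch\setminus(E\cup P)$ can be homotoped in $S$ into $A$. Then every continuum $K\subset J$ which misses $\bigcup_nf^{-n}(E\cup P)$ equals $\Phi(K')$ for some continuum $K'\subset Y$.
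\end{proposition}

\begin{proof}
\emph{Step 1: Homotopies with bounded tracks.}
Let $W$ be one of the finitely many components of $\Ch\setminus(E\cup P)$. There is a compact surface $W^*$ with a continuous map to $\Ch$ which takes its interior homeomorphically onto $W$. Push $W^*$ along a collar into a compact subset of $W$, and then homotope this compact set into $A$ within $S$.

The tracks which start over $J$ form a compact family of paths missing $P\setminus J$. Compose them with the radial retraction $\Ch\setminus(P\setminus J)\to L$. We obtain a homotopy in $L\setminus P$ from the inclusion of $W\cap J$ to a map into $A$. By Lemma~\ref{lem:paths} its tracks $\alpha$ satisfy $|\alpha|\leq C$.

\emph{Step 2: Passing to the limit.}
For each $n$, the continuum $f^n(K)$ lies in some $W\cap J$. Lifting the homotopy by $f^n$ moves $K$ into $f^{-n}(A)$, and moves each point a $d_n$-distance at most $C$. As $\Phi_n$ is a homeomorphism, the resulting continuum is $\Phi_n(K_n)$ for a continuum $K_n\subset Y_n$.

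For $m\leq n$ let $K_{n,m}$ be the projection of $K_n$ to $Y_m$. Then $\Phi_m(K_{n,m})$ is within Hausdorff $d_0$-distance $C\lambda^{-m}$ of $K$. Along a subsequence of $n$, the sets $K_{n,m}$ converge for every $m$ to a continuum $K'_m\subset Y_m$, and $K'_{m+1}$ projects onto $K'_m$. The inverse limit $K'\subset Y$ is a continuum which projects onto each $K'_m$. By \eqref{eq:shadow}, $\Phi(K')$ is within Hausdorff distance $C\lambda^{-m}$ of $K$ for every $m$, so it equals $K$.
\end{proof}

\section{Splitting along a multicurve}\label{sec:split}

Let $\Gamma$ be a non-empty invariant multicurve. In this section we turn the decomposition along $\Gamma$ (see \cite{Pil03}) into a full subsystem, and prove Theorem~\ref{thm:main}.

\subsection{Pieces and small maps}\label{ssec:pieces}
Let $\Gamma^+$ consist of $\Gamma$ and one peripheral curve about each point of $P$, all disjoint and in the interior of $L$. Remove from $\Ch$ thin open annuli about these curves, and discard the discs containing the points of $P$. We call the remaining components \emph{pieces}. Each is a compact planar surface with at least three boundary curves.

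Let $A$ be the disjoint union of one point, the curves of $\Gamma^+$, and the pieces. Give the point \emph{rank} $0$, the peripheral curves rank $1$, the curves of $\Gamma$ rank $2$, and the pieces rank $3$. We choose a homotopy into $A$ on each component $X$ of $f^{-1}(A)$ as follows.

If $X$ is null-homotopic in $S$, send it to the point. If $X$ is any other curve, it is isotopic to a curve of $\Gamma^+$, and we let $\iota$ be a homeomorphism onto that curve. If $X$ is any other surface, let $\widehat X$ be its union with those complementary discs which miss $P$. The boundary curves of $\widehat X$ are isotopic to curves of $\Gamma^+$. When $\widehat X$ is an annulus, send $X$ into the corresponding curve.

In the remaining case, $\widehat X$ is isotopic to a union of pieces and annuli joining them. Every curve of $\Gamma$ is isotopic to a component of $f^{-1}(\bigcup\Gamma)$, and this component misses $\widehat X$. So $\widehat X$ is isotopic to a single piece $\Sigma$, and we let $\iota:X\to\Sigma$ be the embedding given by the isotopy. Different $X$ of this kind have disjoint $\widehat X$, so they give different pieces. We write $X=\Sigma'$ and $f_*\Sigma=f(\Sigma')$.

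This defines a full subsystem. Preimages of peripheral curves are peripheral or trivial, so for every $X$,
\begin{equation}\label{eq:rank}
\text{the component containing }\iota(X)\text{ has rank at most that of }f(X).
\end{equation}

Replacing $f$ by an iterate replaces $T_p$ by a power and the return maps by iterates. This affects none of our statements, so we assume that every $f_*$-periodic piece is fixed.

We use the theorems of Thurston \cite{DH93} and McMullen \cite[Appendix B]{McM94} in their marked form \cite{BCT14}: a marked post-critically finite branched covering with a periodic critical point is combinatorially equivalent to a rational map if and only if $r(T_2)<1$ for every non-empty multicurve. The following consequence is well known.

\begin{lemma}\label{lem:small}
Let $\Sigma$ be a fixed piece. There is a marked rational map $(g,P_g)$ satisfying our standing assumptions, with $|P_g|<|P|$, together with an embedding $h:\Sigma\to\Ch\setminus P_g$ and a homeomorphism $h':\Sigma'\to g^{-1}(h\Sigma)$, so that:
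\begin{enumerate}
\item each complementary disc of $h\Sigma$ contains exactly one point of $P_g$;
\item $gh'=hf$, and $h'$ is homotopic to $h\iota$ in $\Ch\setminus P_g$.
\end{enumerate}
\end{lemma}

We call $g$ the \emph{small map} of $\Sigma$.

\begin{proof}
Cap each boundary curve of $\Sigma$ with a disc whose centre is marked. Extend $f\iota^{-1}:\iota\Sigma'\to\Sigma$ by coning to a branched covering $F$ of the resulting sphere. Since $\Gamma\neq\emptyset$, some boundary curve of $\Sigma$ is essential, so there are fewer than $|P|$ marked points.

Essential boundary curves of $\Sigma'$ map to essential boundary curves of $\Sigma$, so $F$ has a cycle of such curves. The product of the degrees around this cycle exceeds $1$, since otherwise it would be a multicurve for $f$ with $r(T_2)\geq1$. Thus $F$ has a periodic critical point.

Any multicurve for $F$ can be isotoped into $\Sigma$. It is then a multicurve for $f$, and its matrix for $F$ is bounded entrywise by its matrix for $f$. So $F$ is equivalent to a rational map $g$. That is, $g\phi_1=\phi_0F$ for homeomorphisms $\phi_0,\phi_1$ which are isotopic relative to the marked points. Take $h=\phi_0|_\Sigma$ and $h'=\phi_1\iota$.
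\end{proof}

\subsection{The model for a small map}
Let $Y_\Sigma$ be the limit space of the subsystem $(\Sigma,\Sigma',\iota)$. By Lemma~\ref{lem:small} it is also the limit space, with the same cells, of the full subsystem $(h\Sigma,g^{-1}(h\Sigma),h\iota h'^{-1})$ for $g$. Here we choose the set $L$ for $g$ large enough to contain the homotopy. So there are two maps
\[
\Phi_f:Y_\Sigma\to J_f,\qquad\Phi_g:Y_\Sigma\to J_g.
\]

\begin{lemma}\label{lem:compare}
The following hold, and also hold with $f$ and $g$ exchanged.
\begin{enumerate}
\item If $p>\Confdim J_g$ and $\delta>0$, then the family of sets $\Phi_f(K)$, where $K\subset Y_\Sigma$ is a continuum with $\diam_0\Phi_f(K)\geq\delta$, is $p$-null.
\item If $K\subset Y_\Sigma$ is a continuum and $\Phi_f(K)$ is non-degenerate, then so is $\Phi_g(K)$.
\item The set $\Phi_f(\Phi_g^{-1}(x))$ is finite for each $x\in J_g$.
\end{enumerate}
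\end{lemma}

\begin{proof}
A continuum $\Phi_f(K)$ of diameter at least $\delta$ meets at least $\delta\lambda^n$ tiles of level $n$. By Lemma~\ref{lem:transfer}, used twice, $\Phi_g(K)$ meets at least $\delta\lambda^n/C$ tiles of level $n$ for $g$. For some $n=n(\delta)$ this forces $\diam_n\Phi_g(K)\geq1$, by \eqref{eq:count}. As $d_n$ and $d_0$ are uniformly equivalent on $J_g$, we get $\diam_0\Phi_g(K)\geq\delta'$ for some $\delta'=\delta'(\delta)>0$. This proves (2), and (1) follows from Theorem~\ref{thm:kkc} and Lemma~\ref{lem:transfer}.

By Lemma~\ref{lem:transfer} again, the set in (3) meets a bounded number of tiles at each level, so it is finite.
\end{proof}

\subsection{The model for the multicurve}
Let $Y_\Gamma$ be the limit space of the subsystem formed by $\bigcup\Gamma$ and the essential components of its preimage. A \emph{word} is a sequence $c_0,c_1,\ldots$ of these components with $f(c_i)=\iota(c_{i+1})$. Since $\Gamma$ is invariant, every finite word extends to an infinite one.

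As $\iota$ is a homeomorphism on each component, a point of $Y_\Gamma$ is determined by an infinite word and an arbitrary point $y_0\in c_0$. So $Y_\Gamma$ is a disjoint union of circles, one for each infinite word. Let $\cS$ be the family of these circles.

\begin{lemma}\label{lem:circles}
The family $\Phi(\cS)$ is $p$-null if and only if $r(T_p)<1$. It is contained in $\cC_\delta$ for some $\delta>0$.
\end{lemma}

\begin{proof}
Triangulate each curve of $\Gamma$ with three vertices and three edges. For a word $w$ of length $n$, let $d_w$ be the product of the degrees of its letters. All circles whose words begin with $w$ meet the same $6d_w$ cells of level $n$, and no other circle meets these cells. By convexity the optimal weight is constant on them, so
\[
\Mod_p(\cS,\cV_n)=\sum_w(6d_w)^{1-p}=6^{1-p}\sum_{\gamma,\gamma'}T_p^n(\gamma,\gamma').
\]
The first claim now follows from Lemma~\ref{lem:transfer}. The image of each circle under $\Phi_n$ is homotopic to an essential curve, so its diameter is bounded below. The same bound holds in the limit.
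\end{proof}

\subsection{Continua which avoid the cuts}

\begin{proposition}\label{prop:structure}
If $\Gamma$ is thin, there is a countable set $D\subset J$ so that for every non-degenerate continuum $K\subset J$, some $f^j(K)$ satisfies one of the following:
\begin{enumerate}
\item it meets $D$;
\item it belongs to $\Phi(\cS)$;
\item it equals $\Phi_f(K')$ for a fixed piece $\Sigma$ and a continuum $K'\subset Y_\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $E$ be as in Definition~\ref{def:thin}, and begin with $D=(E\cup P)\cap J$. Each component of $\Ch\setminus(E\cup P)$ can be homotoped into a piece. So if (1) fails for every $j$, Proposition~\ref{prop:lift} gives $K=\Phi(K')$ for a continuum $K'$ in the limit space of the full subsystem of Subsection~\ref{ssec:pieces}.

The $i$th coordinate of $K'$ lies in one component $X_i$ of $f^{-1}(A)$. Let $A_i$ be the component of $A$ containing $\iota(X_i)$, so that $A_{i+1}=f(X_i)$. By \eqref{eq:rank} the rank of $A_i$ is non-decreasing. Forward images of $K$ are non-degenerate, so by \eqref{eq:shadow} we may replace $K$ by one of them and assume that the rank is constant.

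The rank is not $0$, since then $K'$ would be a point. If it is $3$, then $X_i=A_i'$ and $A_{i+1}=f_*A_i$. This sequence reaches a fixed piece, and (3) holds.

If the rank is $1$ or $2$, then each $X_i$ is a curve on which $\iota$ is a homeomorphism. So $K'$ lies in the circle determined by the sequence $(X_i)$. By Lemma~\ref{lem:transfer}, the number of cells of level $n$ meeting $K'$ tends to infinity. For large $n$, therefore, the connected set $K'$ maps onto the whole curve $A_n$ under $y\mapsto f(y_{n-1})$. Then $s^n(K')$ is an entire circle. In rank $2$ this gives (2).

In rank $1$, if $A_i$ surrounds the point $x\in P$, then $A_{i+1}$ surrounds $f(x)$ and $X_i$ is the component of $f^{-1}(A_{i+1})$ surrounding $x$. So there are at most $|P|$ such circles. We add one point of the image of each to $D$, and then (1) holds.
\end{proof}

The same argument proves the following statement, which involves no multicurve.

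\begin{lemma}\label{lem:discs}
Let $E$ be a finite graph with $E\cap J$ countable. If each component of $\Ch\setminus(E\cup P)$ lies in an open topological disc containing at most one point of $P$, then $J$ has a countable transversal.
\end{lemma}

\begin{proof}
Use the full subsystem consisting of just the point and the peripheral curves. Proposition~\ref{prop:lift} applies to it, and only ranks $0$ and $1$ occur in the proof above. So $\bigcup_jf^{-j}(D)$ is a transversal.
\end{proof}

\subsection{The formula}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the lower bound, let $p>\Confdim J_f$, so that $p>1$. By Theorem~\ref{thm:kkc} and Lemma~\ref{lem:circles} we have $r(T_p)<1$, and hence $p\geq Q(\Gamma)$.

Let $g$ be the small map of a fixed piece $\Sigma$. Since $\Ch\setminus P_g$ deformation retracts to $h\Sigma$, Proposition~\ref{prop:lift} applies to $g$ with $E=\emptyset$. So every non-degenerate continuum in $J_g$ either has a forward image meeting $P_g$, or is the $\Phi_g$-image of a continuum in $Y_\Sigma$. By Lemma~\ref{lem:compare}(1), with $f$ and $g$ exchanged, the continua of the second kind form a countable union of $p$-null families. Theorem~\ref{thm:countable}, applied to $g$, gives $\Confdim J_g\leq p$.

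For the upper bound, assume that $\Gamma$ is thin, and let $p$ exceed $Q(\Gamma)$ and every $\Confdim J_{g_i}$. The entries of $T_p$ are non-increasing in $p$, so $r(T_p)<1$, and $\Phi(\cS)$ is $p$-null by Lemma~\ref{lem:circles}. The continua in Proposition~\ref{prop:structure}(3) form a countable union of $p$-null families by Lemma~\ref{lem:compare}(1). Theorem~\ref{thm:countable} now gives $\Confdim J_f\leq p$.
\end{proof}

The last result of this section was used in the proof of Corollary~\ref{cor:one}.

\begin{proposition}\label{prop:up}
Suppose that $\Gamma$ is thin, that $Q(\Gamma)=1$, and that the Julia set of each small map $g$ has a countable transversal $D_g$. Then $J_f$ has a countable transversal.
\end{proposition}

\begin{proof}
Words are paths in the directed graph with adjacency matrix $T_1$, and $r(T_1)\leq1$ by continuity. So each strongly connected component of this graph is a vertex or a single cycle, and $\cS$ is countable. Add one point of each member of $\Phi(\cS)$ to the set $D$ of Proposition~\ref{prop:structure}.

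Also add the sets $\Phi_f(\Phi_g^{-1}(D_g))$. These are countable by Lemma~\ref{lem:compare}(3), and by Lemma~\ref{lem:compare}(2) their union meets every non-degenerate continuum of the form in Proposition~\ref{prop:structure}(3). Now $\bigcup_jf^{-j}(D)$ is a countable transversal.
\end{proof}

\section{Existence of thin multicurves}\label{sec:existence}

It remains to find a thin multicurve when $J$ is not a carpet. Producing periodic arcs from touching Fatou components goes back to Pilgrim \cite{Pil94}, and passing from such arcs to a multicurve is a step in the algorithm of \cite{DHS}. We give the argument in the form we need.

Each Fatou component is a disc with a centre and a family of internal rays. The rays land, the landing point depends continuously on the angle, and $f$ maps rays to rays \cite{Mil06}. Every point of $P\setminus J$ is a centre, and the centres of the periodic components lie in $P$.

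\begin{lemma}\label{lem:graph}
If $J$ is not a Sierpi\'nski carpet, there is a finite forward invariant graph $G$, with $G\cap J$ finite, which contains either an arc joining two points of $P$, or a simple loop through a point of $P$ with points of $P$ on both sides.
\end{lemma}

\begin{proof}
Let $\Theta$ be the disjoint union of the circles of angles of the periodic Fatou components. The map $f$ induces an expanding covering $\tau$ of $\Theta$. Let $\pi:\Theta\to J$ be the landing map.

Suppose first that $\pi(\Theta)$ meets $P$. Then it contains a repelling periodic point of $P$, and some periodic internal ray lands there (see \cite[\S18]{Mil06}). Let $G$ be the orbit of the closure of this ray.

Suppose now that $\pi(\Theta)$ misses $P$. Then it contains no critical point, so $f$ expands small distances on it by a definite factor. By Whyburn's characterisation of the carpet \cite{Why58}, two distinct internal rays have the same landing point. The orbit of this point eventually enters $\pi(\Theta)$, so it misses $P$ and the critical points. Hence the two rays remain distinct under iteration. We obtain $\theta,\theta'\in\Theta$ with $\pi(\theta)=\pi(\theta')$ and $\tau^j\theta\neq\tau^j\theta'$ for all $j$.

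By expansion, infinitely many of the pairs $(\tau^j\theta,\tau^j\theta')$ are a definite distance from the diagonal. Choose two of these pairs which are very close to each other. The orbit segment between them is closely shadowed by a periodic orbit of $\tau\times\tau$. This gives two distinct periodic rays whose landing points have orbits that stay close forever. So the landing points coincide. Let $G$ be the orbit of the union of the two closed rays.

If the rays have different centres we are done. Otherwise $G$ is a cycle of simple loops $\alpha_j$, $j\in\mathbb Z/r\mathbb Z$, each containing exactly one point of $P$. Suppose each $\alpha_j$ bounds an open disc $\Delta_j$ missing $P$. As $|P|\geq3$, this disc is unique. The component of $f^{-1}(\Delta_{j+1})$ adjacent to $\alpha_j$ is a disc bounded by $\alpha_j$, which misses $P$ and is mapped homeomorphically. So it is $\Delta_j$, and $f^r$ is a homeomorphism of $\Delta_0$ onto itself. But $f^r$ multiplies the angle of $\Delta_0$ at the centre by a local degree of at least $2$, a contradiction.
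\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trichotomy}]
Suppose $J$ is not a carpet, and let $G$ be given by Lemma~\ref{lem:graph}. The sets $E_n=f^{-n}(G\cup P)$ form an increasing sequence of finite graphs, possibly with isolated vertices, each meeting $J$ in a finite set. Choose regular neighbourhoods $N_n$ of $E_n$, with $N_n$ in the interior of $N_{n+1}$.

All the boundary curves of all the $N_n$ are disjoint, so they fall into finitely many isotopy classes in $S$. Let $\Gamma$ consist of one such curve from each essential class that occurs in $\partial N_n$ for infinitely many $n$. Since $f^{-1}(N_n)$ is a regular neighbourhood of $E_{n+1}$, the multicurve $\Gamma$ is invariant.

Each component of $\Ch\setminus E_n$ can be homotoped within itself off $N_n$. For large $n$ we have $\bigcup\Gamma\subset N_n$, so $\Gamma$ is thin. If $\Gamma\neq\emptyset$, we are done.

If $\Gamma=\emptyset$, choose $n$ so that no curve of $\partial N_n$ is essential, and let $W$ be a component of $\Ch\setminus E_n$. By the choice of $G$, some component of $\Ch\setminus W$ contains at least two points of $P$. The corresponding boundary curve is not essential, so this component contains all but at most one point of $P$. Its complement is a disc containing $W$. By Lemma~\ref{lem:discs}, $J$ has a countable transversal.
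\end{proof}

\begin{thebibliography}{McM94}

\bibitem[BLM16]{BLM16} M. Bonk, M. Lyubich and S. Merenkov, \emph{Quasisymmetries of Sierpi\'nski carpet Julia sets}, Adv. Math. 301 (2016).

\bibitem[BK13]{BK13} M. Bourdon and B. Kleiner, \emph{Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups}, Groups Geom. Dyn. 7 (2013).

\bibitem[BCT14]{BCT14} X. Buff, G. Cui and L. Tan, \emph{Teichm\"uller spaces and holomorphic dynamics}, Handbook of Teichm\"uller theory, Vol.~IV, Eur. Math. Soc., 2014.

\bibitem[Car13]{Car13} M. Carrasco Piaggio, \emph{On the conformal gauge of a compact metric space}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).

\bibitem[Car14]{Car14} M. Carrasco Piaggio, \emph{Conformal dimension and canonical splittings of hyperbolic groups}, Geom. Funct. Anal. 24 (2014).

\bibitem[CM20]{CM} M. Carrasco and J. M. Mackay, \emph{Conformal dimension of hyperbolic groups that split over elementary subgroups}, arXiv:2007.09030.

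\bibitem[DH93]{DH93} A. Douady and J. H. Hubbard, \emph{A proof of Thurston's topological characterization of rational functions}, Acta Math. 171 (1993).

\bibitem[DHS22]{DHS} D. Dudko, M. Hlushchanka and D. Schleicher, \emph{A canonical decomposition of postcritically finite rational maps and their maximal expanding quotients}, preprint, 2022.

\bibitem[HP08]{HP08} P. Ha\"{\i}ssinsky and K. M. Pilgrim, \emph{Thurston obstructions and Ahlfors regular conformal dimension}, J. Math. Pures Appl. 90 (2008).

\bibitem[HP09]{HP09} P. Ha\"{\i}ssinsky and K. M. Pilgrim, \emph{Coarse expanding conformal dynamics}, Ast\'erisque 325 (2009).

\bibitem[HP12]{HP12} P. Ha\"{\i}ssinsky and K. M. Pilgrim, \emph{Quasisymmetrically inequivalent hyperbolic Julia sets}, Rev. Mat. Iberoam. 28 (2012).

\bibitem[IS10]{IS10} Y. Ishii and J. Smillie, \emph{Homotopy shadowing}, Amer. J. Math. 132 (2010).

\bibitem[Kin17]{Kin17} K. Kinneberg, \emph{Conformal dimension and boundaries of planar domains}, Trans. Amer. Math. Soc. 369 (2017); arXiv:1507.04698.

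\bibitem[Mac10]{Mac10} J. M. Mackay, \emph{Spaces and groups with conformal dimension greater than one}, Duke Math. J. 153 (2010).

\bibitem[McM94]{McM94} C. T. McMullen, \emph{Complex dynamics and renormalization}, Ann. of Math. Stud. 135, Princeton Univ. Press, 1994.

\bibitem[Mil06]{Mil06} J. Milnor, \emph{Dynamics in one complex variable}, 3rd ed., Ann. of Math. Stud. 160, Princeton Univ. Press, 2006.

\bibitem[Nek14]{Nek14} V. Nekrashevych, \emph{Combinatorial models of expanding dynamical systems}, Ergodic Theory Dynam. Systems 34 (2014).

\bibitem[Nek26]{Nek26} V. Nekrashevych, \emph{Conformal dimension and self-similar groups}, arXiv:2610.19260.

\bibitem[Par22]{Par22} I. Park, \emph{Julia sets with Ahlfors-regular conformal dimension one}, arXiv:2209.13384.

\bibitem[Pil94]{Pil94} K. M. Pilgrim, \emph{Cylinders for iterated rational maps}, Ph.D. thesis, University of California, Berkeley, 1994.

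\bibitem[Pil03]{Pil03} K. M. Pilgrim, \emph{Combinations of complex dynamical systems}, Lecture Notes in Math. 1827, Springer, 2003.

\bibitem[PT21]{PT21} K. M. Pilgrim and D. P. Thurston, \emph{Ahlfors-regular conformal dimension and energies of graph maps}, preprint, 2021.

\bibitem[Why58]{Why58} G. T. Whyburn, \emph{Topological characterization of the Sierpi\'nski curve}, Fund. Math. 45 (1958).

\end{thebibliography}

\end{document}
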